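\documentclass[11pt,twoside]{article}
\usepackage[textwidth=6in,textheight=8.2in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bd}{\mathbf d}
\newcommand{\ii}{\mathrm i}
\newcommand{\Lip}{\mathrm{Lip}}
\allowdisplaybreaks

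\begin{document}
\title{\textbf{AVERAGING AND HEAT CONDUCTION FOR METASTABLE SYSTEMS OF HARD DISCS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider hard discs that are confined to neighbouring chaotic billiard cells and can touch only in regions of size $\eps$. When $\eps=0$ every disc keeps its energy, so there is a continuum of invariant sets. These become metastable when $\eps>0$. We prove that on the time scale $\eps^{-3}$ the energies converge to the Markov jump process predicted by Gaspard and Gilbert. If the contact regions are driven by an ergodic process, the convergence is quenched and the rates are obtained by averaging. For a ring of $N$ discs, we derive the heat equation for small variations of temperature, in a joint limit where $\eps$ is polynomially small in $N$. The main tool is a coupling theorem: polynomially small noise can be added to the dynamics without visibly changing the law of polynomially long orbits. The results apply to the original Gaspard--Gilbert model.
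\end{abstract}

\tableofcontents

\section{Introduction}
A metastable system equilibrates quickly inside each of several regions of its phase space and passes between them only rarely. In applications such as molecular dynamics \cite{SS}, one discards the fast motion and describes the rare transitions by a Markov jump process. The basic mathematical question is whether this reduction follows from equations of motion that contain no noise.

For chaotic interval maps the answer is well developed. Keller and Liverani computed exchange rates between metastable states \cite{KL}. Gonz\'alez-Tokman, Hunt and Wright identified the limiting invariant density \cite{GTHW}, and Dolgopyat and Wright obtained the limiting jump process and the diffusion coefficient \cite{DW}. Annealed results for random perturbations are due to Bahsoun and Vaienti \cite{BV}. Our starting point is the quenched theory of Gonz\'alez-Tokman and Peters \cite{GTP1,GTP2}. They showed that, under ergodic forcing, the limit is governed by the Markov chain whose rates are the averaged sizes of the holes. See \cite{BK,MV} for recent developments. Two larger aims are stated in this literature: hyperbolic systems of higher dimension in \cite{GTHW}, and transport coefficients of billiards in \cite{DW}.

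Both aims meet in the problem of deriving Fourier's law from mechanics \cite{BLR}. Bunimovich, Liverani, Pellegrinotti and Suhov introduced systems of hard discs, each trapped in its own cell but able to collide with its neighbours \cite{BLPS}. Gaspard and Gilbert \cite{GG1,GG2} proposed to study them in the limit of rare collisions, where the metastable states are labelled by the vector of energies. Their programme has two steps. The first is to show that the energies converge to an explicit Markov jump process. The second is to derive the heat equation from that process.

To our knowledge, neither step has been carried out, and the first has remained open even for two discs. Heuristic and numerical support for it, in a related model, is given in \cite{BGNST}, and a one-particle equidistribution theorem designed for it is proved in \cite{BNST}. The difficulty is that the interacting system is a semi-dispersing billiard of high dimension, where the spectral and coupling methods used for one particle are not available. Towards the second step, spectral gaps of the limiting processes are studied in \cite{GKS,S1}, and their Green--Kubo conductivity in \cite{S2}. Related derivations exist in other regimes: energy diffusions for weakly coupled geodesic flows \cite{DL}, the heat equation for a harmonic chain under external chaotic forcing \cite{CLO}, and fluid equations for dilute gases through the Boltzmann equation \cite{BGS,DHM}.

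In this paper we complete the first step for any finite number of discs, and the second for small variations of temperature on a ring.

\subsection{Statement of main results}
We consider $N$ particles indexed by the vertices of a finite graph. Particle $i$ has position $q_i$ in a planar billiard table $Q_i$, velocity $v_i$ and energy $E_i=|v_i|^2/2$. For an edge $e=\{i,j\}$, the distance $d_e$ between $Q_i$ and $Q_j$ is attained at two facing corners. The two particles collide elastically at time $t$ if
\[
|q_i-q_j|=d_e+\eps\beta_{e,\sigma^{\lfloor t\rfloor}\omega},
\]
where $\sigma$ is an ergodic transformation of a probability space $(\Omega,\mathcal F,\PP)$. When $\beta\equiv1$, this is an autonomous Hamiltonian system of hard discs, and only the initial condition is random. We write $\mu$ for the product measure with uniform positions and standard Gaussian velocities.

For $e=\{i,j\}$, put $u_i=\sqrt{2E_i}\cos\theta_i$, $u_j=\sqrt{2E_j}\cos\theta_j$ and
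\begin{equation}\label{eq:gen}
\G_e\phi(E)=\int_0^{2\pi}\!\!\int_0^{2\pi}(u_j-u_i)_+\,\big[\phi(E')-\phi(E)\big]\,\frac{d\theta_i\,d\theta_j}{4\pi^2},
\end{equation}
where $E'$ is obtained from $E$ by moving the energy $(u_j^2-u_i^2)/2$ from $j$ to $i$. This is the Gaspard--Gilbert generator. The constants $\gamma_e>0$ below are given explicitly in \eqref{eq:gamma}, and the hypotheses are listed in Section~\ref{sec:model}.

\begin{thmx}\label{thm:A}
Assume \textbf{(I1)}--\textbf{(I3)} and \textbf{(P1)}--\textbf{(P2)}, and fix an absolutely continuous initial distribution. For $\PP$-a.e.\ $\omega$, as $\eps\to0$, the process $(E(t\eps^{-3}))_{t\ge0}$ converges in distribution, in the Skorokhod topology, to the Markov jump process with generator
\[
\bar\G=\sum_e\gamma_e\Big(\int_\Omega\beta_{e,\omega}^3\,d\PP(\omega)\Big)\G_e .
\]
\end{thmx}

Theorem~\ref{thm:markov} gives a version with a polynomial error, valid for polynomially many particles. This allows us to reach the macroscopic scale. For a ring of $N$ particles and $\phi\in C(\R/\Z)$, put
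\[
Y_N(\phi)=\frac1{\sqrt N}\sum_{j\in\Z/N\Z}\phi(j/N)(E_j-1),
\]
and let $Y_N^t(\phi)$ be its value at time $tN^2\eps^{-3}$. The universal constant $\kappa\in(0,\infty)$ is defined by the variational formula \eqref{eq:kappa}.

\begin{thmx}\label{thm:B}
There is an absolute constant $K_0$ with the following property. Consider rings satisfying \textbf{(I1)}--\textbf{(I3)} and \textbf{(P1)}--\textbf{(P2)}, with $\gamma_e=\gamma$ and $\beta_e=\beta$ independent of $e$ and $N$. Let $\phi,\psi\in C(\R/\Z)$, and let $\vartheta_t$ solve
\[
\partial_t\vartheta=\mathsf D\,\partial_x^2\vartheta,\qquad \vartheta_0=\psi,\qquad \mathsf D=\kappa\gamma\int_\Omega\beta_\omega^3\,d\PP(\omega).
\]
For $\PP$-a.e.\ $\omega$ and every $t\ge0$, the following hold as $N\to\infty$ with $\eps\le N^{-K_0}$.
\begin{itemize}
\item[(a)] If the particles start independently, with uniform positions and with $v_j$ Maxwellian at temperature $1+N^{-1/2}\psi(j/N)$, then $\E\,Y_N^t(\phi)\to\int\phi\,\vartheta_t\,dx$.
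\item[(b)] If the initial distribution is $\mu$, then $\E[Y_N^t(\phi)Y_N^0(\psi)]\to\int\phi\,\vartheta_t\,dx$.
\end{itemize}
\end{thmx}

We do not treat temperature differences of order one, or the limit $N\to\infty$ at fixed $\eps$.

No mixing property of the interacting system is used in the proofs. Its place is taken by the following result, in which $a>0$ is a small absolute constant.

\begin{thmx}\label{thm:C}
Assume \textbf{(I1)}, \textbf{(I2)}, \textbf{(P1)} and \textbf{(P2)}. For every $K$ there is $K'$ such that the following holds for small $\eps$, all $\omega$ and all $N\le\eps^{-a}$. Modify the dynamics by adding to the state, at each integer time, a prescribed vector of length at most $\eps^{K'}$. The original and the modified motions, both started from $\mu$, can be coupled so that with probability at least $1-\eps^K$ they are within $\eps^K$ of each other at all integer times up to $\eps^{-K}$.
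\end{thmx}

Theorem~\ref{thm:C} lets us smooth the present state at no cost, even when it is tested jointly with the past. Mixing in single cells then erases the past long before the next collision. The comparison of chaotic and noisy dynamics has precedents in the statistical stability theory of Ornstein and Weiss \cite{OW} and in the method of Liverani, Saussol and Vaienti \cite{LSV}. Our proof uses only convexity of the obstacles, and needs neither hyperbolicity nor a growth lemma.

The paper is organised as follows. Section~\ref{sec:prelim} recalls facts about billiards, and Section~\ref{sec:model} describes the initial system and its perturbations. Theorem~\ref{thm:C} is proved in Section~\ref{sec:kicks}. Section~\ref{sec:holes} contains estimates on the holes, which lead to Theorem~\ref{thm:A} in Section~\ref{sec:jump}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:heat}. In Section~\ref{sec:example} we verify the hypotheses for the model of Gaspard and Gilbert.

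\section{Preliminaries}\label{sec:prelim}
We refer to \cite{CM} for background on billiards.

\begin{definition}
A \emph{cell} is a compact connected planar domain $Q$ bounded by finitely many $C^3$ curves, along each of which the exterior of $Q$ is locally convex. The curves meet only at \emph{corners}, with interior angles in $(0,\pi)$. We write $\varphi^t$ for the billiard flow at unit speed on $\Sigma=Q\times S^1$, and $m$ for the normalised volume on $\Sigma$.
\end{definition}

Since there are no cusps, a billiard path of bounded length in a cell has a bounded number of reflections \cite[Section 2.4]{CM}. Billiard flows preserve volume. This gives the \emph{flux formula}: the initial states that reach a hypersurface $\{\rho(q)=c\}$ at a time in $dt$, with state in $dq\,dv$, have volume
\begin{equation}\label{eq:flux}
|v\cdot\nabla\rho|\;\delta(\rho(q)-c)\,dq\,dv\,dt .
\end{equation}
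The next lemma is the standard monotonicity property of semi-dispersing billiards; see \cite{LW}.

\begin{lemma}\label{lem:form}
Consider a billiard orbit in $\R^d$ that reflects transversally off locally convex obstacles, and a solution $(\delta q,\delta v)$ of the linearised equations. Then $|\delta q|$ is continuous in time and changes at rate at most $|\delta v|$. Over any time interval, $\delta q\cdot\delta v$ increases by at least $\int|\delta v|^2dt$.
\end{lemma}
\begin{proof}
In free flight $\delta v$ is constant and is the derivative of $\delta q$. At a reflection, let $n$ be the normal pointing into the table, $\mathcal K\ge0$ its derivative along the boundary, and $v$ the incoming velocity. The collision point moves by $\xi=\delta q-\frac{n\cdot\delta q}{n\cdot v}v$. Differentiating the reflection law shows that $\delta q$ is replaced by its mirror image, and that $\delta q\cdot\delta v$ increases by $2|n\cdot v|\,\xi\cdot\mathcal K\xi\ge0$.
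\end{proof}

Throughout, $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Euclidean Lipschitz constant.

\section{Confined discs and their perturbations}\label{sec:model}
\subsection{The initial system}
The tables $Q_i$ lie in the plane, or on a flat cylinder or torus. We assume the following.
\begin{itemize}
\item[\textbf{(I1)}] Cells.\\
Each $Q_i$ is a cell.
\item[\textbf{(I2)}] Facing corners.\\
For each edge $e=\{i,j\}$, the distance $d_e>0$ between $Q_i$ and $Q_j$ is attained only at a pair of corners $p_{ij}\in Q_i$, $p_{ji}\in Q_j$. The two sides of $Q_i$ leave $p_{ij}$ on opposite sides of the vector $n_{ij}=(p_{ij}-p_{ji})/d_e$, at angles $\alpha_{ij}^\pm\in(0,\pi/2)$ to it. Different edges use different corners.
\item[\textbf{(I3)}] Mixing in each cell.\\
For each cell and each $p$ there is $C_p$ such that, for Lipschitz $A,B$ on $\Sigma$ and $t\ge1$,
\[
\big|m(A\cdot B\circ\varphi^t)-m(A)m(B)\big|\le C_p\,t^{-p}\|A\|_{\Lip}\|B\|_{\Lip}.
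\]
\end{itemize}
We show in Section~\ref{sec:example} that \textbf{(I3)} holds for every cell with strictly dispersing sides. When $N$ varies, the cells and the facing pairs are taken, up to isometry, from a fixed finite list. We put
\begin{equation}\label{eq:gamma}
\gamma_e=\frac{(\tan\alpha_{ij}^++\tan\alpha_{ij}^-)(\tan\alpha_{ji}^++\tan\alpha_{ji}^-)}{6\,|Q_i|\,|Q_j|}.
\end{equation}

The phase space is $X=\prod_i(Q_i\times\R^2)\subset\R^{4N}$. In the initial system, which we call the \emph{free flow}, the particles move independently in their cells. The vector of speeds $\bs=(s_i)$, $s_i=|v_i|$, is then conserved. We identify functions of the energies with functions of $\bs$, and write $\bar g$ for the conditional expectation of $g$ given $\bs$ under $\mu$.

\subsection{The perturbations}
\begin{itemize}
\item[\textbf{(P1)}] Ergodic driving.\\
$\sigma$ is ergodic and preserves $\PP$. The functions $\beta_e:\Omega\to[0,\beta^*]$ are measurable, for a constant $\beta^*$.
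\item[\textbf{(P2)}] Elastic collisions.\\
During $[n,n+1)$, when the particles of an edge $e=\{i,j\}$ reach distance $d_e+\eps\beta_{e,\sigma^n\omega}$, they exchange the components of their velocities along $q_i-q_j$. If some pair is closer than this at time $n$, the state is called \emph{overlapping}, and it is frozen until time $n+1$.
\end{itemize}
The evolution is defined almost everywhere, is invertible, and preserves $\mu$.

\begin{remark}
Freezing is only a convention that keeps $\mu$ invariant. By Lemma~\ref{lem:geom}(a), it occurs before time $t\eps^{-3}$ with probability $O(N(1+t)\eps)$. When $\beta\equiv1$, the overlapping states form an invariant set of measure $O(N\eps^4)$. One may then condition on its complement without affecting Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{remark}

Constants $C$, and the meaning of ``small $\eps$'', do not depend on $N$ or $\omega$. For $e=\{i,j\}$ and $r\ge0$, let
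\[
A_e(r)=\frac1{|Q_i||Q_j|}\int_{Q_i\times Q_j}\delta(|q_i-q_j|-d_e-r)\,dq_i\,dq_j .
\]

\begin{lemma}\label{lem:geom}
There is $r_*>0$, less than half the distance between any two corners of a cell, such that the following hold for every edge $e=\{i,j\}$.
\begin{itemize}
\item[(a)] $|q_i-p_{ij}|+|q_j-p_{ji}|\le C(|q_i-q_j|-d_e)$ on $Q_i\times Q_j$.
\item[(b)] While both particles are within $r_*$ of their facing corners, $|q_i-q_j|$ is a convex function of time, for the free and for the interacting flow. In particular, they collide at most once in such a period.
\item[(c)] On a billiard path in $Q_i$ of length at most $r_*/2$, the points within distance $r\le r_*/2$ of $p_{ij}$ lie on a subpath of length at most $Cr$.
\item[(d)] $A_e(r)=\gamma_er^3+O(r^4)$ as $r\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
By \textbf{(I2)}, near $p_{ij}$ the depth $n_{ij}\cdot(q_i-p_{ij})$ is comparable to $|q_i-p_{ij}|$, and the inward normals have inner product with $n_{ij}$ bounded below by a positive constant. The sum of the two depths is at most $|q_i-q_j|-d_e$. This proves (a) near the corners, and compactness gives it elsewhere.

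The distance is convex along straight motion. A reflection of particle $i$ adds to $v_i$ a positive multiple of a normal that has positive inner product with $q_i-q_j$. So it increases the derivative of the distance, as does a reflection of $j$ or a collision of the pair. This is (b).

In the same way, the depth is convex along a path near the corner. The set where it is at most $r$ is therefore one subpath. That subpath consists of boundedly many segments in a ball of radius $Cr$, which gives (c).

For (d), magnify by $1/r$ about the corners. The cells become wedges and the level set becomes the hyperplane on which the depths sum to $1$, up to $C^1$ errors $O(r)$. The wedge of $Q_i$ has width $x(\tan\alpha_{ij}^++\tan\alpha_{ij}^-)$ at depth $x$, and $\int_0^1x(1-x)\,dx=1/6$.
\end{proof}

From now on,
\[
R=\eps^{-a},\qquad N\le R,\qquad h=1/\lceil10R/r_*\rceil ,
\]
where the absolute constant $a\le1/10$ is fixed in Section~\ref{sec:jump}. We write $A\lesssim B$ if $A\le CR^pB$ for an absolute exponent $p$ that does not depend on $a$. A state is \emph{fast} if some speed exceeds $R$. The measure of the fast states is smaller than every power of $\eps$.

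\begin{definition}
A \emph{step} is the evolution map of \textbf{(P2)} over a time of length between $\eps$ and $h$, with constant parameters $\beta_e\in[0,\beta^*]$. It is \emph{free} if all $\beta_e=0$. We write $T^0$ for the free step of duration $h$. Given $\omega$, we write $T_k$ for the step from time $kh$ to time $(k+1)h$.
\end{definition}

Suppose a step starts from a non-overlapping state with all speeds at most $2R$. Join $i$ and $j$ into a \emph{cluster} if they start within $r_*/2$ of their facing corners, and let each remaining particle be a cluster by itself. As long as the clusters evolve separately, speeds are below $3R$ and each particle moves at most $3r_*/10$. By Lemma~\ref{lem:geom}(a), different clusters therefore do not interact during the step. By Lemma~\ref{lem:geom}(b), each cluster has at most one binary collision, and hence at most $C$ collisions in all.

\section{Stability under small kicks}\label{sec:kicks}
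In this section we prove Theorem~\ref{thm:C}. We match each orbit with the kicked orbit that has the same initial and final \emph{positions}, and show that this matching nearly preserves volume. We first discard the orbits that come close to singularities.

\begin{definition}
A state $x$ that is not fast is \emph{$\eta$-regular} for a step $S$ if the ball $B(x,\eta)$ lies in $X$ and one of the following holds.
\begin{itemize}
\item[(i)] The ball consists of overlapping states, so that $S$ is the identity on it.
\item[(ii)] The ball contains no overlapping state. Its orbits have only transversal collisions at smooth points of the boundary of their clusters' configuration spaces, and none before time $\eta$. On the ball, $S$ is $C^2$ and $\|DS\|,\|D^2S\|\le1/\eta$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:reg}
For every $K$ there is $K_1\ge1$ such that, for small $\eps$ and every step $S$, the states that are not $\eps^{K_1}$-regular have measure at most $\eps^K$.
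\end{lemma}
\begin{proof}
Let $\zeta$ be a large power of $\eps$. Discard the fast states, and the states within $\zeta$ of a wall or of a collision surface; the latter have measure $\lesssim\zeta$. The remaining overlapping states satisfy (i). Near the other states, $S$ is a product over clusters. There are at most $CN$ possible clusters, so it suffices to treat one.

A cluster is a billiard in dimension two or four. Its faces are uniformly $C^3$ and pairwise uniformly transversal, since the collision surface makes an angle of at least $\pi/4$ with each wall. Call a state \emph{$\zeta$-critical} if it is within $\zeta$ of two faces, or within $\zeta$ of one face with normal speed at most $\zeta$. These states have measure $\lesssim\zeta^2$. An orbit that is $\zeta$-critical at some moment remains $CR^2\zeta$-critical for time $\zeta$, because reflection in a face preserves the speed normal to it. By invariance of the measure, the orbits that are $\zeta$-critical at some moment of the step have measure $\lesssim\zeta$. We discard them, together with those that end within $\zeta$ of a face.

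Whenever a remaining orbit is within $\zeta^3$ of a face, its normal speed exceeds $\zeta$. It therefore meets that face within time $2\zeta^2$, forwards or backwards, at distance at least $\zeta/2$ from the other faces. Apply the implicit function theorem at each of the at most $C$ collisions. Each application loses a fixed power of $\zeta$. So there is a constant $C'$ such that the orbits starting within $\zeta^{C'}$ have the same collisions, and the first two derivatives of $S$ there are at most $\zeta^{-C'}$.
\end{proof}

Let $S_0,\dots,S_{n-1}$ be steps and let $w_0,\dots,w_{n-1}:\R^{4N}\to\R^{4N}$ be $C^1$ maps, called \emph{kicks}. Orbits $\bx=(x_0,\dots,x_n)$ and kicked orbits $\by=(y_0,\dots,y_n)$ are defined by
\[
x_{k+1}=S_kx_k,\qquad y_{k+1}=S_k\big(y_k+w_k(y_k)\big).
\]
A kicked orbit is \emph{killed} if it leaves the domain of a step. Theorem~\ref{thm:C} is a special case of the following.

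\begin{theorem}\label{thm:kick}
For every $K$ there is $K'\ge K$ such that the following holds for small $\eps$. If $n\le\eps^{-K}$ and $\|w_k\|_{C^1}\le\eps^{K'}$ for all $k$, there is a coupling of $x_0\sim\mu$ and $y_0\sim\mu$ under which, with probability at least $1-\eps^K$, the orbit $\by$ is not killed and $|\bx-\by|\le\eps^K$.
\end{theorem}
\begin{proof}
By appending a step, we may assume that $S_{n-1}$ is free. By Lemma~\ref{lem:reg} and the invariance of $\mu$, there is a power $\eta\le\eps$ of $\eps$ such that
\[
X_*=\{x_0:\ x_k\text{ is $\eta$-regular for $S_k$ for all }k<n\}
\]
has measure at least $1-\eps^K/2$. Put $\delta=\eps^{K'}$ and fix $x_0\in X_*$. Write $q(z)$ for the positions of a state $z$. For sequences $\bz$ with $|\bz-\bx|<\eta/2$, define
\[
\Psi_w(\bz)=\Big(q(z_0),\ q(z_n),\ \big(z_{k+1}-S_k(z_k+w_k(z_k))\big)_{k<n}\Big).
\]
This is a map between spaces of the same dimension. Let $\Psi_0$ be the same map without kicks.

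\setcounter{step}{0}
\begin{step}
The inverse of $D\Psi_0(\bx)$ is bounded by a power of $1/\eps$.
\end{step}
Take tangent vectors $\xi_k=(\delta q_k,\delta v_k)$, and let
\[
f_k=\xi_{k+1}-DS_k\,\xi_k,\qquad F=|\delta q_0|+|\delta q_n|+\sum_k|f_k|,\qquad M=\max_k|\xi_k|.
\]
We must bound $M$ in terms of $F$. In each step that is not frozen, evolve $\xi_k$ by the linearised flow. Let $I$ be the sum of $\int|\delta v|^2dt$ over these steps. Write $\mathcal Q(\xi)=\delta q\cdot\delta v$. Lemma~\ref{lem:form} and telescoping give
\[
I\le\sum_k\big[\mathcal Q(\xi_{k+1}-f_k)-\mathcal Q(\xi_k)\big]\le MF+F^2 .
\]
The same lemma gives $|\delta q_k|\le F+\sqrt{nI}$ for all $k$. If step $k$ is not frozen, it has no collision before time $\eta$, so $|\delta v_k|^2\le I/\eta$. If it is frozen, $\xi_k$ is within $F$ of the vector at the next step that is not frozen. Finally, $|\xi_n|\le|\xi_{n-1}|/\eta+F$. Hence $M\le C\eta^{-2}(F+\sqrt{nI})$. If $M\ge F$, this gives $M\le C\eta^{-2}\sqrt{nMF}$. In all cases, $M\le Cn\eta^{-4}F$.

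\begin{step}
There is an injective map $\Theta:X_*\to X$ such that the kicked orbit of $\Theta x_0$ is close to $\bx$ and has the same initial and final positions.
\end{step}
Let $\Lambda$ be a power of $1/\eps$, independent of $K'$, that bounds $2/\eta$, the dimension $4N(n+1)$, the norm of $D\Psi_0(\bx)^{-1}$, the Lipschitz constant of $D\Psi_0$, and $\delta^{-1}\|\Psi_w-\Psi_0\|_{C^1}$. Then
\begin{equation}\label{eq:nearid}
\|D\Psi_0(\bx)^{-1}D\Psi_w(\bz)-\mathrm{Id}\|\le\Lambda^2\big(|\bz-\bx|+\delta\big).
\end{equation}
For large $K'$, this is at most $1/2$ on $B(\bx,\Lambda^{-3})$. So $\Psi_w$ and $\Psi_0$ are injective on this ball. By the contraction principle, the ball contains exactly one $\by$ with $\Psi_w(\by)=\Psi_0(\bx)$, and $|\by-\bx|\le2\Lambda^2\delta$. This $\by$ is a kicked orbit, and we set $\Theta x_0=y_0$.

If $\Theta x_0=\Theta x_0'$, the two kicked orbits coincide. Then $|\bx-\bx'|\le4\Lambda^2\delta$ and $\Psi_0(\bx)=\Psi_0(\bx')$, so $x_0=x_0'$.

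\begin{step}
The map $\Theta$ nearly preserves $\mu$.
\end{step}
By the implicit function theorem and uniqueness, $\Theta$ is locally the restriction of a $C^1$ map satisfying $\Gamma_w\circ\Theta=\Gamma_0$. Here $\Gamma_w(z_0)$ is the pair of initial and final positions of the kicked orbit of $z_0$.

The change of variables from $\bz$ to $z_0$ and the defects $z_{k+1}-S_k(z_k+w_k(z_k))$ is triangular with identity blocks on the diagonal. Consequently $|\det D\Psi_w(\by)|=|\det D\Gamma_w(y_0)|$, and likewise without kicks. By \eqref{eq:nearid},
\[
|\det D\Theta(x_0)|=\frac{|\det D\Psi_0(\bx)|}{|\det D\Psi_w(\by)|}=1+O(\Lambda^5\delta).
\]
Since $x_0$ is not fast, the densities of $\mu$ at $x_0$ and $y_0$ have ratio $1+O(\Lambda^3\delta)$. As $\Theta$ is injective, it pushes $(1-C\Lambda^5\delta)\mu|_{X_*}$ forward to a measure dominated by $\mu$. Couple this part of $\mu$ by $y_0=\Theta x_0$, and the remainder arbitrarily. Taking $K'$ large completes the proof.
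\end{proof}

\section{Estimates on the holes}\label{sec:holes}
For $e=\{i,j\}$, let $O_e=\{|q_i-q_j|\le d_e+\beta^*\eps\}$. The \emph{hole} $H_e$ is the set of states whose free orbit meets $O_e$ during $[0,h]$, and $H=\bigcup_eH_e$. Every $T_k$ agrees with $T^0$ outside $H$. Since both maps are invertible,
\begin{equation}\label{eq:sameimage}
T_kH=T^0H\quad\text{up to a null set.}
\end{equation}
This identity reduces all questions about returns to questions about the free flow.

\begin{lemma}\label{lem:holes}
Given $\bs$ with $s_i,s_j\le R$, the conditional measure of $H_e$ is $\lesssim\eps^3$. Moreover,
\[
\mu\big(H_e\cap(T^0)^{-l}H_{e'}\big)\lesssim\eps^4
\]
uniformly over $l\ge0$ if $e\ne e'$, and uniformly over $l\ge1$ if $e=e'$.
\end{lemma}
\begin{proof}
We ignore fast states. Lemma~\ref{lem:geom}(a) gives $\mu(O_e)\le C\eps^4$. The first claim follows from this, \eqref{eq:flux} and Lemma~\ref{lem:geom}(d).

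Suppose $e\neq e'$. Some particle of $e'$ does not belong to $e$, and it must come within $C\eps$ of a given corner during a given step. This event is independent of $H_e$, and has probability $\lesssim\eps$ by \eqref{eq:flux}.

Suppose $e=e'$ and $l=1$. By Lemma~\ref{lem:geom}(b), the orbit is in $O_e$ at time $h$. This has probability at most $C\eps^4$.

Finally, suppose $e=e'$ and $l\ge2$. We use the fact that the two particles must return at the same moment, which constrains their speeds. We may assume that the initial state is outside $O_e$. Parametrise it by the time and the state of its first entry into $O_e$. Fix the entry time, the positions, the directions of motion and $s_j$. A return happens a time $t\in[(l-1)h,(l+1)h]$ after the entry. By Lemma~\ref{lem:geom}(c) applied to particle $j$, the time $t$ lies in a fixed interval of length $C\eps/s_j$.

The path of particle $i$ does not depend on $s_i$. By the same lemma, the arclength $s_it\le R(l+1)h$ must lie in one of $Cl$ fixed intervals of length $C\eps$. Each of them confines $s_i$ to an interval of length $CR\eps/(s_jlh)$. So the admissible values of $s_i$ have Lebesgue measure $\lesssim\eps/s_j$. Integrate against \eqref{eq:flux}, whose density in the speeds is at most $CRs_is_j$. The result is $\lesssim\eps A_e(\beta^*\eps)\lesssim\eps^4$.
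\end{proof}

\begin{lemma}\label{lem:rate}
Let $S^e$ be a step of duration $h$ in which only $e=\{i,j\}$ has a nonzero parameter $\beta_e$. For bounded $\phi$, put $g=\phi(\bs\circ S^e)-\phi(\bs)$. Then $\bar g=hA_e(\eps\beta_e)\,\G_e\phi$ wherever $s_i,s_j\le R$.
\end{lemma}
\begin{proof}
There is at most one binary collision in the step, and $g=0$ if there is none. By Lemma~\ref{lem:geom}(b), an incoming state on the collision surface can be moved backwards by the free flow for time $h$ without meeting that surface again. So the colliding initial states correspond bijectively to incoming states and times in $[0,h]$. Apply \eqref{eq:flux} with $\rho=|q_i-q_j|$, and measure the angles $\theta_i,\theta_j$ from $q_i-q_j$. The integral over the angles is \eqref{eq:gen} for all positions, and the remaining integral is $hA_e(\eps\beta_e)$.
\end{proof}

\section{Characterisation of the limiting jump process}\label{sec:jump}
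\subsection{A quantitative Markov property}
Fix $\omega$. Let $P_{t,t'}$ be the transition operators of the Markov jump process whose generator at time $t$ is
\[
\G(t)=\eps^3\sum_e\gamma_e\,\beta_{e,\sigma^{\lfloor t\rfloor}\omega}^3\,\G_e .
\]
This process conserves $|\bs|$, and its total jump rate is at most $CN\eps^3|\bs|$.

\begin{lemma}\label{lem:lip}
If $|\phi|\le1$, the Lipschitz constant of $P_{t,t'}\phi$ in $\bs$ exceeds that of $\phi$ by at most $CN\eps^3(t'-t)$.
\end{lemma}
\begin{proof}
For fixed angles, a jump is a $1$-Lipschitz map of $\bs$: one forms the velocities, exchanges two coordinates and takes norms. Couple two copies so that they jump with the same edge and angles at the smaller of the two rates. Until a jump is unmatched, their distance does not increase. Unmatched jumps occur at a rate of at most $CN\eps^3$ times that distance.
\end{proof}

\begin{theorem}\label{thm:markov}
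There is an absolute $a>0$ such that the following holds for small $\eps$, all $\omega$ and all $N\le\eps^{-a}$. Let $x_k$ be the state at time $kh$, and let $0\le n_0\le n$ with $nh\le\eps^{-3-a}$. If $f=f(x_0,\dots,x_{n_0})$ and $\phi=\phi(\bs)$ are $\eps^{-1}$-Lipschitz and bounded by $1$, then
\[
\Big|\int f\cdot\big[\phi(\bs(x_n))-P_{n_0h,nh}\phi(\bs(x_{n_0}))\big]\,d\mu(x_0)\Big|\le\eps^{1/4}.
\]
\end{theorem}
\begin{proof}
Put $\phi_k=P_{kh,nh}\phi$. By Lemma~\ref{lem:lip}, these functions are $2\eps^{-1}$-Lipschitz. The expression in square brackets is $\sum_{k=n_0}^{n-1}\Delta_k(x_k)$, where
\[
\Delta_k=\big[\phi_{k+1}(\bs\circ T_k)-\phi_{k+1}(\bs)\big]-\big[\phi_k(\bs)-\phi_{k+1}(\bs)\big].
\]
Let $g_{k,e}$ be the function in Lemma~\ref{lem:rate} for $\phi_{k+1}$ and the parameter $\beta_e$ of $T_k$. Put $L=\lceil\eps^{-1/2}/h\rceil$. We centre each increment, replace the preceding $L$ steps by free ones, and then insert a kick.

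\setcounter{step}{0}
\begin{step}\label{st:centre}
$\big\|\Delta_k-\sum_e(g_{k,e}-\bar g_{k,e})\big\|_{L^1(\mu)}\lesssim\eps^4$.
\end{step}
The first bracket in $\Delta_k$ equals $\sum_eg_{k,e}$ unless the state is fast, overlapping or in two different holes. These exceptions have measure $\lesssim\eps^4$ by Lemma~\ref{lem:holes}. The second bracket is $h\G(kh)\phi_{k+1}+O(N^2\eps^6|\bs|^2)$. By Lemmas~\ref{lem:rate} and~\ref{lem:geom}(d), its $L^1$ distance from $\sum_e\bar g_{k,e}$ is $\lesssim\eps^4$.

\medskip
In the next two steps, fix $k\ge n_0+L$ and $e=\{i,j\}$. Write $g=g_{k,e}$ and $x_k'=(T^0)^Lx_{k-L}$. Both $x_k$ and $x'_k$ have law $\mu$.

\begin{step}
$\int|(g-\bar g)(x_k)-(g-\bar g)(x_k')|\,d\mu\lesssim\eps^{7/2}$.
\end{step}
The two states agree outside the event $\mathcal B$ that $x_{k-l}\in H$ for some $1\le l\le L$. We have $\mu(\mathcal B)\lesssim L\eps^3$, and $|\bar g|\lesssim\eps^3$ away from fast states. So the terms involving $\bar g$ contribute $\lesssim L\eps^6$.

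The function $g$ is bounded by $2$ and vanishes outside $H$. Decomposing according to the first visit to $H$ in the window gives
\[
\mu(\mathcal B\cap\{x_k'\in H\})\le\sum_{l=1}^L\mu\big(H\cap(T^0)^{-l}H\big).
\]
Decomposing according to the last visit gives
\[
\mu(\mathcal B\cap\{x_k\in H\})\le\sum_{l=1}^L\mu\big(T_{k-l}H\cap(T^0)^{-(l-1)}H\big).
\]
The two sums are equal by \eqref{eq:sameimage}, and they are $\lesssim L\eps^4\lesssim\eps^{7/2}$ by Lemma~\ref{lem:holes}.

\begin{step}
$\big|\int f\cdot(g-\bar g)(x_k')\,d\mu\big|\lesssim\eps^{7/2}$.
\end{step}
The function $g$ depends only on the states of $i$ and $j$ and on the other speeds. Apply Lemma~\ref{lem:reg} to the system formed by $i$ and $j$. Outside a set of measure $\eps^4$, the function $g$ is Lipschitz with constant a power of $1/\eps$. Extend it to a bounded Lipschitz function of the same variables. Multiply by a cut-off that vanishes when $\min(s_i,s_j)\le\eps^{1/4}$ and equals $1$ when $\min(s_i,s_j)\ge2\eps^{1/4}$. Call the result $g_*$.

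The slow speeds have probability $O(\eps^{1/2})$, so the first claim of Lemma~\ref{lem:holes} gives $\|g-g_*\|_{L^1(\mu)}\lesssim\eps^{7/2}$. It therefore suffices to treat $G=g_*-\bar g_*$. This function also has a Lipschitz constant that is a power of $1/\eps$.

Apply Theorem~\ref{thm:kick} to $T_0,\dots,T_{k-L-1}$ followed by $L$ free steps. Use one kick, just before the free steps, which adds a constant $w\in\R^8$ to the states of $i$ and $j$. It does not affect the arguments of $f$. We obtain a power $\delta$ of $\eps$ such that, for all $|w|\le\delta$,
\[
\int f\cdot G\big((T^0)^Lx_{k-L}\big)\,d\mu=\int f\cdot G\big((T^0)^L(x_{k-L}+w)\big)\,d\mu+O(\eps^4).
\]
The integrand is taken to be zero on killed orbits. Average over $w$ against a smooth probability density of scale $\delta$.

Fix a value of $x_{k-L}$ that is not fast, and write the kicked velocities in polar coordinates. For fixed speeds, the integral over positions and directions is a correlation of two functions on $\Sigma_i\times\Sigma_j$ under $\varphi_i^{s_iLh}\times\varphi_j^{s_jLh}$. Their Lipschitz norms are bounded by a fixed power of $1/\eps$, and one of them, $G$, has mean zero. The correlation vanishes unless $s_i,s_j\ge\eps^{1/4}$, in which case both flow times are at least $\eps^{-1/4}$. Apply \textbf{(I3)} in the variable of $i$ and then in that of $j$. For large $p$, the average over $w$ is $O(\eps^4)$. This proves the step.

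\medskip
There are $\lesssim\eps^{-3}$ indices $k\ge n_0+L$, and each contributes $\lesssim\eps^{7/2}$. Each of the remaining $L$ indices contributes $\lesssim\eps^3$, by Step~\ref{st:centre}. The total is at most $CR^p\eps^{1/2}$ with $p$ absolute. Choose $a$ so that $ap<1/4$.
\end{proof}

\subsection{Averaging}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
Here $N$ is fixed. By Birkhoff's theorem, for $\PP$-a.e.\ $\omega$ the functions $t\mapsto\beta^3_{e,\sigma^{\lfloor t\eps^{-3}\rfloor}\omega}$ converge weak-$*$ to their means. The operators $\G_e$ are bounded on functions on any ball $\{|\bs|\le r\}$. Passing to the limit in each term of the Dyson series gives
\[
P_{t\eps^{-3},t'\eps^{-3}}\longrightarrow e^{(t'-t)\bar\G}
\]
in operator norm on each such ball. Rounding a time to a multiple of $h$ changes the energies with probability $o(1)$. Repeated use of Theorem~\ref{thm:markov} and Lemma~\ref{lem:lip} now gives convergence of finite-dimensional distributions when the initial density with respect to $\mu$ is bounded and Lipschitz. Such densities are dense in $L^1(\mu)$, so the same holds in general.

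It remains to exclude jumps that occur close together. Start from $\mu$ and fix $t$. Let $\mathcal N^\eps$ be the number of binary collisions before time $t\eps^{-3}$, and $\mathcal N$ the number of jumps of the limit process before time $t$. The limit process is stationary, as shown in Lemma~\ref{lem:dir} below. By \eqref{eq:flux} and Lemma~\ref{lem:geom}(d), $\limsup\E\mathcal N^\eps\le\E\mathcal N$.

Given a partition of $[0,t]$, let $\mathcal N_*^\eps$ and $\mathcal N_*$ count the intervals at whose endpoints the energy vectors differ. This count is a lower semicontinuous function of finitely many values of the path, so $\liminf\E\mathcal N_*^\eps\ge\E\mathcal N_*$. The probability that some interval contains two collisions is at most $\E(\mathcal N^\eps-\mathcal N_*^\eps)$. Its upper limit is at most $\E(\mathcal N-\mathcal N_*)$, which tends to zero with the mesh. By absolute continuity, this probability is also small for the given initial distribution. Outside this event, a time change no larger than the mesh takes the path to its discretisation. Convergence in the Skorokhod topology follows.
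\end{proof}

\section{The heat equation}\label{sec:heat}
In this section we study the generator $\G=\sum_e\G_e$ on the ring $\Z/N\Z$, and then return to the discs. The variational formula below is of the standard type \cite{Sp,S2}. Conditioning on an interval and identifying the boundary terms is taken from Varadhan's non-gradient method \cite{V}. We apply it directly to a resolvent, so no many-particle spectral gap is needed.

\subsection{The conductivity}
Let $\pi$ be the law of independent exponential energies of mean one, on $\Z$ or on the ring. Write $\|\cdot\|_p$ for the norm of $L^p(\pi)$, and $\tau$ for the shift with $\tau E_j=E_{j+1}$. Let $\mathfrak m(dE,dE')$ be $\frac12\pi(dE)$ times the jump kernel of $\G_{\{0,1\}}$. Put $\nabla F=F(E')-F(E)$, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathfrak m)$. For $f\in L^4(\pi)$ depending on finitely many sites, let $\bd f=\sum_j\nabla\tau^jf$. Define
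\begin{equation}\label{eq:kappa}
\kappa=\inf_f\|\nabla E_1+\bd f\|^2 .
\end{equation}
Put $S=E_0+E_1$, and let $\Pi$ be the conditional expectation given $S$ and the other energies.

\begin{lemma}\label{lem:dir}
The measure $\mathfrak m$ is symmetric, so $\pi$ is reversible for every $\G_e$. For $F\in L^4(\pi)$,
\begin{equation}\label{eq:dir}
C^{-1}\pi\big(\sqrt S\,|F-\Pi F|^2\big)\le\|\nabla F\|^2\le C\pi\big(\sqrt S\,|F|^2\big).
\end{equation}
Moreover, $0<\kappa<\infty$.
\end{lemma}
\begin{proof}
Given $S$, the vector $(v_0,v_1)/\sqrt{2S}=(u_0,w_0,u_1,w_1)$ is uniform on the unit sphere of $\R^4$. The squares of its coordinates have a density proportional to $|u_0w_0u_1w_1|^{-1}$ on the simplex. The fractions of $S$ at site $0$ before and after a jump are $\alpha=u_0^2+w_0^2$ and $\alpha'=u_1^2+w_0^2$, and $\alpha$ is uniform on $(0,1)$ under $\pi$. The average of $(u_1-u_0)_+$ over signs is $\frac12\max(|u_0|,|u_1|)$. With $z=w_0^2$, the jump density from $\alpha$ to $\alpha'$ is therefore a constant multiple of
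\[
\sqrt S\int_{(\alpha+\alpha'-1)_+}^{\min(\alpha,\alpha')}\frac{dz}{\sqrt{z\,(z+1-\alpha-\alpha')\,(\min(\alpha,\alpha')-z)}} .
\]
This is symmetric. One of the first two factors under the root vanishes at the lower limit, and the other is at most $1$. So the integral is at least $\int_0^1(z(1-z))^{-1/2}dz$, which gives the lower bound in \eqref{eq:dir}. The upper bound follows from symmetry, since the total rate is at most $2\sqrt S$.

Taking $f=0$ shows $\kappa<\infty$. Given $f$, let $F=E_1+\sum_{|j|\le r}\tau^jf$ with $r$ large. Then $\nabla F=\nabla E_1+\bd f$, and $\pi(F(E_1-E_0))=1$ by telescoping. Since $\Pi(E_1-E_0)=0$, the Cauchy--Schwarz inequality and \eqref{eq:dir} give $1\le C\pi(S^{3/2})\|\nabla F\|^2$. Hence $\kappa>0$.
\end{proof}

Let $J$ be the projection of $\nabla E_1$ onto the orthogonal complement of the functions $\bd f$. It is a limit of functions $\nabla E_1+\bd f$, and
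\begin{equation}\label{eq:J}
\langle\bd f,J\rangle=0\ \text{ for all }f,\qquad \langle\nabla E_1,J\rangle=\kappa .
\end{equation}

\subsection{The macroscopic limit}
\begin{proposition}\label{prop:heat}
For $\phi\in C(\R/\Z)$, locally uniformly in $t\ge0$,
\[
\big\|e^{tN^2\G}Y_N(\phi)-Y_N(e^{\kappa t\partial_x^2}\phi)\big\|_2\longrightarrow0\qquad(N\to\infty).
\]
\end{proposition}
\begin{proof}
By density and conservation of energy, it suffices to treat a non-constant Fourier mode $\phi(x)=e^{\ii k_0x}$. Put $k=k_0/N$, fix $\lambda>0$, and let
\[
Y=\sum_je^{\ii kj}(E_j-1),\qquad V=\lambda k^2(\lambda k^2-\G)^{-1}Y,\qquad c_N=N^{-1}\pi(VY^*),
\]
where $*$ denotes complex conjugation. We shall prove that
\begin{equation}\label{eq:goal}
c_N\longrightarrow\frac\lambda{\lambda+\kappa}\qquad\text{for every }\lambda>0.
\end{equation}
By convergence of Stieltjes transforms, the spectral measure of $-\G/k^2$ for the unit vector $Y/\sqrt N$ then tends to $\delta_\kappa$, which gives the proposition.

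Identify the ring with the integers in $(-N/2,N/2]$. We have $\tau^{-j}V=e^{\ii kj}V$, and hence $\pi(V(E_j-1))=e^{\ii kj}c_N$. The normalised resolvent is a Markov operator preserving $\pi$, so $\|V\|_2\le\sqrt N$ and $\|V\|_4\le C\sqrt N$. If $F\in L^4(\pi)$ transforms under shifts as $V$ does, all edges contribute equally to the Dirichlet form, and
\begin{equation}\label{eq:weak}
N\langle\nabla V,\nabla F\rangle=\lambda k^2\,\pi\big((Y-V)F^*\big).
\end{equation}
Taking $F=V$ shows that $\xi_N=\nabla V/(\ii k)$ is bounded in $L^2(\mathfrak m)$. We compute $\langle\xi_N,J\rangle$ in two ways.

\setcounter{step}{0}
\begin{step}\label{st:test}
$\langle\xi_N,J\rangle=\lambda(1-c_N)+o(1)$.
\end{step}
For a local $f$ of mean zero, take $F=Y+\ii k\sum_je^{\ii kj}\tau^jf$ in \eqref{eq:weak}. We have $\|F-Y\|_2=O(|k|\sqrt N)$ and $\nabla F=\ii k(\nabla E_1+\bd f+O(k))$. Hence $\langle\xi_N,\nabla E_1+\bd f\rangle=\lambda(1-c_N)+o(1)$. Now let $\nabla E_1+\bd f$ approach $J$.

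\medskip
Let $\E_I$ be the conditional expectation given the energies in $I$, and put $n=\lfloor1/|k|\rfloor<N/4$.

\begin{step}\label{st:bdry}
Let $W=\E_{[-n,1]}V-\E_{[-n,0]}V$. Then $\nabla W-c_N\nabla E_1\to0$ weakly in $L^2(\mathfrak m)$.
\end{step}
Split according to whether $\sqrt S\ge1/N$. Since $\pi(S<N^{-2})\le N^{-4}$, \eqref{eq:dir} gives
\begin{equation}\label{eq:slow}
\|V-\Pi V\|_2^2\le CN\|\nabla V\|^2+C\|V\|_4^2N^{-2}\le C/N .
\end{equation}
The function $\Pi V$ is symmetric in $E_0,E_1$, and the same estimate holds on every edge. So exchanging two sites at distance $\ell$ changes $V$ by at most $C\ell N^{-1/2}$ in $L^2(\pi)$.

Let $V=\sum_AV_A$ be the orthogonal Hoeffding decomposition: $V_A$ depends on the sites in $A$ and has mean zero in each of them. The norm $\|V_A\|_2$ is unchanged when $A$ is rotated. Consider a family $\mathfrak A$ of nonempty sets of diameter less than $N/2$, no two of which are translates. All their rotations are distinct, so
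\begin{equation}\label{eq:orbit}
\sum_{A\in\mathfrak A}\|V_A\|_2^2\le\|V\|_2^2/N\le1 .
\end{equation}
The function $W$ is the sum of the $V_A$ with $1\in A\subset[-n,1]$. Hence $\|W\|_2\le1$.

For $1\le y\le\ell=\lfloor N^{1/3}\rfloor$, let $W_y$ be the sum of the $V_{A\cup\{y\}}$ with $0\in A\subset[-n,0]$. All these sets have $0$ as their second largest element, so \eqref{eq:orbit} gives $\sum_y\|W_y\|_2^2\le1$. Exchanging the sites $1$ and $y$ gives $\|W_1\|_2\le\|W_y\|_2+C\ell N^{-1/2}$. Therefore
\begin{equation}\label{eq:W1}
\|W_1\|_2\le CN^{-1/6}.
\end{equation}

Expand in the Laguerre polynomials $L_l$, which are orthonormal for the exponential law:
\[
\E_{[-n,1]}V=\sum_{j,l\ge0}b_{jl}\,L_j(E_0)L_l(E_1),
\]
where $b_{jl}$ depends on the sites in $[-n,-1]$. Then $W$ is the sum over $l\ge1$, and $W_1$ is the sum over $j,l\ge1$. By the Laguerre addition formula, the square-integrable functions of $S$ are spanned by the polynomials $\sum_{j+l=r}L_j(E_0)L_l(E_1)$, $r\ge0$. So the corresponding coefficients of $\Pi V$ depend only on $j+l$. Comparing $b_{0l}$ with $b_{1,l-1}$ gives
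\[
\Big(\sum_{l\ge2}\|b_{0l}\|_2^2\Big)^{1/2}\le\|W_1\|_2+2\|V-\Pi V\|_2 .
\]
Since $L_1(E)=1-E$, \eqref{eq:slow} and \eqref{eq:W1} now yield
\[
W=b\,(E_1-1)+r,\qquad b=\E_{[-n,-1]}\big[V(E_1-1)\big],
\]
with $\|b\|_2\le1$, $\|r\|_2\le CN^{-1/6}$ and $\|r\|_4\le C\sqrt N$. Using \eqref{eq:dir} and splitting at $S=\log^2N$, we get $\|\nabla r\|\to0$. Thus $\nabla W=b\,\nabla E_1+o(1)$.

Each fixed permutation of finitely many negative sites changes $b$ by $o(1)$ in $L^2(\pi)$. By the Hewitt--Savage law, every weak limit point of $b$ is constant. Its mean is $e^{\ii k}c_N$, so $b-c_N\to0$ weakly. Multiplication by $\nabla E_1$ is a bounded map from square-integrable functions of the negative sites to $L^2(\mathfrak m)$. This proves the step.

\begin{step}\label{st:div}
$\langle\xi_N,J\rangle=\kappa c_N+o(1)$.
\end{step}
Apply \eqref{eq:J} to $f=\E_{[0,n]}V$. This gives
\[
0=\sum_{j=-1}^ne^{\ii kj}\big\langle\nabla\E_{[-j,n-j]}V,J\big\rangle .
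\]
For $0\le j<n$ the interval contains $0$ and $1$, so $\nabla$ commutes with integrating out the other sites. The term with index $j$ is then $\ii ke^{\ii kj}\langle\xi_N,\E_{[-j,n-j]}J\rangle$. As $\E_IJ\to J$ when $I$ increases to $\Z$, these terms sum to $(e^{\ii kn}-1)\langle\xi_N,J\rangle+o(1)$.

For $j=n$, we have $\nabla\E_{[-n,0]}V=-\nabla W+O(k)$. By Step~\ref{st:bdry} and \eqref{eq:J}, this term is $-e^{\ii kn}\kappa c_N+o(1)$. The mirror image of Step~\ref{st:bdry}, together with $\nabla E_0=-\nabla E_1$, shows that the term $j=-1$ is $\kappa c_N+o(1)$. Since $e^{\ii kn}\to e^{\pm\ii}\ne1$, the step follows.

\medskip
Steps~\ref{st:test} and~\ref{st:div} give \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In (a), let $\rho_N$ be the initial density with respect to $\mu$. In (b), let $\rho_N=Y_N(\psi)$. In both cases $\rho_N$ is a function of the energies that is bounded in $L^4(\pi)$, and so is $Y_N(\phi)$.

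In each of these two functions, truncate the speeds at $N$ and the values at $\pm N$. This changes them by $o(1)$ in $L^2(\pi)$, and makes their Lipschitz norms at most $CN^3$. Both $\mu$ and $\pi$ are invariant, so the truncation errors do not grow in time. For a large absolute $K_0$, Theorem~\ref{thm:markov} with $n_0=0$ gives
\[
\int\rho_N\,Y_N^t(\phi)\,d\mu=\pi\big(\rho_N\,P_{0,tN^2\eps^{-3}}Y_N(\phi)\big)+O(N^2\eps^{1/4})+o(1).
\]
All edges have the same parameters, so $P_{0,tN^2\eps^{-3}}=e^{t_NN^2\G}$. By Birkhoff's theorem, $t_N\to t\gamma\int\beta^3\,d\PP$ for $\PP$-a.e.\ $\omega$. By Proposition~\ref{prop:heat}, the right-hand side is $\pi(\rho_NY_N(\phi_t))+o(1)$, where $\phi_t=e^{\mathsf Dt\partial_x^2}\phi$. In both cases,
\[
\pi\big(\rho_NY_N(\phi_t)\big)=\frac1N\sum_j\psi(j/N)\phi_t(j/N)\longrightarrow\int\psi\,\phi_t\,dx=\int\phi\,\vartheta_t\,dx .\qedhere
\]
\end{proof}

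\begin{remark}
When $\beta\equiv1$, multiplying all velocities by $\sqrt T$ only rescales time. The diffusivity at temperature $T$ is therefore $\sqrt T\,\mathsf D$.
\end{remark}

\section{Example: The Gaspard--Gilbert model}\label{sec:example}
\subsection{The system}
Place fixed discs of radius $\rho_f$ at the points of $\Z^2$. Put one moving disc of radius $\rho_m$ in each of $N$ unit squares. Keep $\rho=\rho_f+\rho_m\in(1/2,1/\sqrt2)$ fixed, and set $\rho_c=\sqrt{\rho^2-1/4}$. The centre of a moving disc is confined to the cell $Q$ obtained by removing from its square the four discs of radius $\rho$ centred at the vertices. Discs in adjacent squares can collide exactly when $\eps=2(\rho_m-\rho_c)$ is positive. A periodic row of squares gives a ring.

\begin{theorem}\label{thm:GG}
Theorems~\ref{thm:A} and~\ref{thm:B} hold for this model with $\beta\equiv1$, and for its driven versions satisfying \textbf{(P1)}--\textbf{(P2)}. For every edge, $\gamma_e=8\rho_c^2/(3|Q|^2)$.
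\end{theorem}

Condition \textbf{(I1)} is clear. A cell has distance $\rho_c$ from each side of its square, attained only at one corner. So \textbf{(I2)} holds with $d_e=2\rho_c$ and $\tan\alpha_{ij}^\pm=2\rho_c$, and \eqref{eq:gamma} gives the stated value. Only \textbf{(I3)} remains.

\subsection{The mixing condition}
For Sinai billiard flows with finite horizon and no corners, \textbf{(I3)} follows from \cite{C07}; see also \cite{BDL}. Our cells have corners, so we give a proof. It combines Theorem~\ref{thm:kick}, which did not use \textbf{(I3)}, with the argument from approximate eigenfunctions and temporal distances of \cite{D98,C07}.

\begin{proposition}
Every cell whose sides have strictly positive curvature satisfies \textbf{(I3)}.
\end{proposition}

Let $F:\mathcal M\to\mathcal M$ be the collision map, $\nu$ its smooth invariant probability measure, and $t_\ell$ the time to the $\ell$-th collision. The one-form $\alpha=v\cdot dq$ on $\mathcal M$ satisfies $dt_\ell=(F^\ell)^*\alpha-\alpha$, and $|d\alpha|$ is a constant multiple of $\nu$. We use three published results. The first two are due to Chernov \cite{C99}, under an expansion condition that De Simoi and T\'oth \cite{DT} proved for these cells.
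\begin{itemize}
\item[(F1)] There is $\theta<1$ such that $|\nu(A\cdot B\circ F^\ell)-\nu(A)\nu(B)|\le C\theta^\ell\|A\|_{\Lip}\|B\|_{\Lip}$.
\item[(F2)] There are families of disjoint stable curves and of disjoint unstable curves, such that each stable curve crosses each unstable curve exactly once. The maps $F^\ell$, respectively $F^{-\ell}$, are smooth on these curves and shrink them to length at most $C\theta^\ell$. The crossing points form a set of positive measure, on which $\nu$ is equivalent to a product of non-atomic probability measures on the two families.
\item[(F3)] \cite{W} If $\mathcal A$ generates a contraction semigroup on a Hilbert space, and $\|(\mathcal A-\ii b)u\|\ge c\|u\|$ for all real $b$ and all $u$ in its domain, then $\|e^{t\mathcal A}\|\le5e^{-ct}$.
\end{itemize}

\begin{proof}
Let $\mathcal X$ be the skew-adjoint generator of $u\mapsto u\circ\varphi^t$ on $L^2(m)$. Let $\mathcal K_\delta$ extend a function by zero to $\R^2\times S^1$, convolve it with an even smooth probability density of scale $\delta$, and restrict the result to $\Sigma$. Let $\tilde{\mathcal K}_\delta$ be the compression of this self-adjoint contraction to functions of mean zero. On those functions, put
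\[
\mathcal A_s=s\mathcal X+\tilde{\mathcal K}_\delta-\mathrm{Id}\quad(1\le s\le2),\qquad \ell=\lceil\log^2\delta\rceil .
\]

\setcounter{step}{0}
\begin{step}\label{st:res}
For small $\delta$, $\|(\mathcal A_s-\ii sb)u\|\ge\ell^{-8}\|u\|$ for all $s$, $b$ and $u$.
\end{step}
Suppose this fails along a sequence $\delta\to0$, with $\|u\|=1$. Put $\zeta=\ell^{-4}$ and $\tilde u=\tilde{\mathcal K}_\delta u$, so that $\|\tilde u\|_{\Lip}\le\delta^{-3}$. Taking the real part of the inner product with $u$ gives $\langle u-\tilde u,u\rangle\le\zeta^2$. Hence
\[
\|u-\tilde u\|+\|(\mathcal X-\ii b)u\|\le C\zeta .
\]
For $t\le1$, it follows that $\|\tilde u\circ\varphi^t-e^{\ii bt}\tilde u\|\le C\zeta$. Also $\|\tilde u\circ\varphi^t-\tilde u\|\le C\delta^{-3}\sqrt t$. If $|b|\ge1$, taking $t=1/|b|$ shows that $|b|\le C\delta^{-6}$.

The function $u$ is absolutely continuous along almost every orbit. Let $u_0$ be its restriction to $\mathcal M$, and let $t_*=1+\sup t_1$. The map $(z,t)\mapsto\varphi^tz$ sends $\nu\times dt$ on $\mathcal M\times[0,t_*]$ to a measure comparable to $m$. Integrating $(\mathcal X-\ii b)u$ along orbits therefore gives
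\begin{equation}\label{eq:trace}
\Big\|\sup_{0\le t\le t_*}|u\circ\varphi^t-e^{\ii bt}u_0|\Big\|_{L^2(\nu)}\le C\zeta .
\end{equation}
In particular, $\|u_0\|_{L^2(\nu)}$ is bounded above and below, and
\begin{equation}\label{eq:eig}
\|u_0\circ F^\ell-e^{\ii bt_\ell}u_0\|_{L^2(\nu)}\le C\ell\zeta .
\end{equation}
Moreover, $u_0$ is within $C\zeta$ of $\int_0^1e^{-\ii bt}\tilde u\circ\varphi^t\,dt$. Discarding orbits near tangencies and corners, as in Lemma~\ref{lem:reg}, shows that this integral is $\delta^{-C}$-Lipschitz outside a set of $\nu$-measure $\delta^{10}$. It is bounded by $\delta^{-3}$. Extending it from the good set gives a function $u_1$ on $\mathcal M$ with
\[
\|u_1\|_{\Lip}\le\delta^{-C},\qquad\|u_1-u_0\|_{L^2(\nu)}\le C\zeta .
\]

Note that $\theta^\ell$ is smaller than every power of $\delta$. By \eqref{eq:eig} and (F1) applied to $|u_1|$, the variance of $|u_0|$ tends to zero. So $|u_0|$ exceeds a positive constant with probability tending to one.

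Suppose that $|b|\le\ell^{-2}$ along a subsequence. Then $bt_\ell\to0$ uniformly, and the same argument applied to $u_1$ shows that $u_0$ is within $o(1)$ of a constant. By \eqref{eq:trace}, so is $u$. This is impossible, since $u$ has mean zero and norm one. Hence we may assume $|b|\ge\ell^{-2}$.

Let $\Gamma$ be an arc from $z$ to $z'$ of a stable curve in (F2). Then $t_\ell(z')-t_\ell(z)=-\int_\Gamma\alpha+O(\theta^\ell)$, and the values of $u_1\circ F^\ell$ at $z$ and $z'$ differ by $O(\delta^{-C}\theta^\ell)$. By \eqref{eq:eig},
\[
\big|u_0(z')-e^{\ii b\int_\Gamma\alpha}u_0(z)\big|\le\mathcal R(z)+\mathcal R(z'),\qquad\|\mathcal R\|_{L^2(\nu)}\le C\ell^{-3},
\]
for a function $\mathcal R$ that does not depend on $\Gamma$. Using $F^{-\ell}$ gives the same inequality on unstable arcs.

Choose two stable and two unstable curves independently, according to the measures in (F2). Each corner of the resulting quadrilateral has a fixed law that is absolutely continuous with respect to $\nu$. Let $Z$ be the integral of $\alpha$ around the quadrilateral. Going once around it, we obtain
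\begin{equation}\label{eq:area}
\ell^2\,|e^{\ii bZ}-1|\longrightarrow0\quad\text{in probability.}
\end{equation}

By Stokes' theorem, $Z$ is a constant times the signed $\nu$-area of the quadrilateral. We claim that its law is absolutely continuous. Fix the unstable curves and one stable curve. Then $Z$ is monotone in the other stable curve. Its increment over an interval of stable curves is at least a constant times the $\nu$-measure of the crossing points on those curves between the two unstable curves. For almost every pair of unstable curves, this defines a measure equivalent to the given one on the stable family. Its image under $Z$ has bounded density, which proves the claim.

Since $|b|\ge\ell^{-2}$, the points $x$ of a bounded interval with $\ell^2|e^{\ii bx}-1|\le c$ have Lebesgue measure $O(c)$, uniformly in $b$ and $\ell$. For small $c$, this contradicts \eqref{eq:area}.

\begin{step}
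The correlations of the deterministic flow decay faster than every power.
\end{step}
Let $\|A\|_{\Lip},\|B\|_{\Lip}\le1$ and $m(B)=0$, and put $\mathcal C(t)=m(A\cdot B\circ\varphi^t)$. This is a Lipschitz function of $t$. Given $p$ and a large $t$, put $\eps=t^{-p-1}$. Take $K'$ from Theorem~\ref{thm:kick} for one particle and $K=3$, and let $\delta=\eps^{K'+1}$.

Consider a particle of speed $s$ whose position and direction are displaced according to the kernel of $\mathcal K_\delta$ at the times of a Poisson process of rate one. It is killed if it is kicked out of the cell. Its generator is $s\mathcal X+\mathcal K_\delta-\mathrm{Id}$. Since $\|\mathcal K_\delta1-1\|\le C\sqrt\delta$, this differs from $\mathcal A_s\oplus0$ by $O(\sqrt\delta)$ in norm. By Step~\ref{st:res} and (F3), the correlation of $A$ and $B$ at time $t$ for this process is at most $5e^{-t/\ell^8}+Ct\sqrt\delta$.

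Except with probability $O(t\eps)$, the kick times are at least $\eps$ apart and at least $\eps$ from $0$ and $t$. Condition on such times and on the displacements, and divide $[0,t]$ into steps accordingly. On speeds at most $3$, each displacement agrees with a kick of $C^1$ norm at most $C\delta$. Let $\chi$ be a tent function of height one supported in $[1,1+\eps]$. Extend $A$ and $B$ to Lipschitz functions on $X$ that do not depend on the speed in $[1/2,3]$. By Theorem~\ref{thm:kick}, the expectations of $\chi(|v_0|)A(x_0)B(x_n)$ with and without kicks differ by $O(\eps^2)$.

Divide by $\int\chi(|v|)\,d\mu$, which is comparable to $\eps$. Since $\mathcal C(st)=\mathcal C(t)+O(t\eps)$ on the support of $\chi$, we conclude that
\[
|\mathcal C(t)|\le Ct\eps+Ct\sqrt\delta+5e^{-t/\ell^8}\le C_p\,t^{-p}.\qedhere
\]
\end{proof}

This verifies \textbf{(I3)} and completes the proof of Theorem~\ref{thm:GG}.

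\footnotesize
\begin{thebibliography}{99}
\bibitem{BV} W.~Bahsoun and S.~Vaienti. Escape rates formulae and metastability for randomly perturbed maps. \emph{Nonlinearity} 26 (2013).
\bibitem{BDL} V.~Baladi, M.~Demers and C.~Liverani. Exponential decay of correlations for finite horizon Sinai billiard flows. \emph{Invent. Math.} 211 (2018).
\bibitem{BGNST} P.~B\'alint, T.~Gilbert, P.~N\'andori, D.~Sz\'asz and I.~P.~T\'oth. On the limiting Markov process of energy exchanges in a rarely interacting ball-piston gas. \emph{J. Stat. Phys.} 166 (2017).
\bibitem{BK} P.~B\'alint and \'A.~Kom\'alovics. ACIM instability of piecewise expanding maps through the lens of metastability. arXiv:2609.11704.
\bibitem{BNST} P.~B\'alint, P.~N\'andori, D.~Sz\'asz and I.~P.~T\'oth. Equidistribution for standard pairs in planar dispersing billiard flows. \emph{Ann. Henri Poincar\'e} 19 (2018).
\bibitem{BGS} T.~Bodineau, I.~Gallagher and L.~Saint-Raymond. From hard sphere dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the Boltzmann--Grad limit. \emph{Ann. PDE} 3 (2017).
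\bibitem{BLR} F.~Bonetto, J.~L.~Lebowitz and L.~Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}. Imperial College Press, 2000.
\bibitem{BLPS} L.~Bunimovich, C.~Liverani, A.~Pellegrinotti and Y.~Suhov. Ergodic systems of $n$ balls in a billiard table. \emph{Comm. Math. Phys.} 146 (1992).
\bibitem{CLO} G.~Canestrari, C.~Liverani and S.~Olla. Heat equation from a deterministic dynamics. arXiv:2310.13338.
\bibitem{C99} N.~Chernov. Decay of correlations and dispersing billiards. \emph{J. Stat. Phys.} 94 (1999).
\bibitem{C07} N.~Chernov. A stretched exponential bound on time correlations for billiard flows. \emph{J. Stat. Phys.} 127 (2007).
\bibitem{CM} N.~Chernov and R.~Markarian. \emph{Chaotic Billiards}. Amer. Math. Soc., 2006.
\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.
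\bibitem{DT} J.~De Simoi and I.~P.~T\'oth. An expansion estimate for dispersing planar billiards with corner points. \emph{Ann. Henri Poincar\'e} 15 (2014).
\bibitem{D98} D.~Dolgopyat. Prevalence of rapid mixing in hyperbolic flows. \emph{Ergodic Theory Dynam. Systems} 18 (1998).
\bibitem{DL} D.~Dolgopyat and C.~Liverani. Energy transfer in a fast-slow Hamiltonian system. \emph{Comm. Math. Phys.} 308 (2011).
\bibitem{DW} D.~Dolgopyat and P.~Wright. The diffusion coefficient for piecewise expanding maps of the interval with metastable states. \emph{Stoch. Dyn.} 12 (2012).
\bibitem{GG1} P.~Gaspard and T.~Gilbert. Heat conduction and Fourier's law by consecutive local mixing and thermalization. \emph{Phys. Rev. Lett.} 101 (2008).
\bibitem{GG2} P.~Gaspard and T.~Gilbert. Heat conduction and Fourier's law in a class of many particle dispersing billiards. \emph{New J. Phys.} 10 (2008).
\bibitem{GTHW} C.~Gonz\'alez-Tokman, B.~R.~Hunt and P.~Wright. Approximating invariant densities of metastable systems. \emph{Ergodic Theory Dynam. Systems} 31 (2011).
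\bibitem{GTP1} C.~Gonz\'alez-Tokman and J.~Peters. Averaging for random metastable systems. arXiv:2406.09672.
\bibitem{GTP2} C.~Gonz\'alez-Tokman and J.~Peters. Jumping for diffusion in random metastable systems. arXiv:2505.22996.
\bibitem{GKS} A.~Grigo, K.~Khanin and D.~Sz\'asz. Mixing rates of particle systems with energy exchange. \emph{Nonlinearity} 25 (2012).
\bibitem{KL} G.~Keller and C.~Liverani. Rare events, escape rates and quasistationarity: some exact formulae. \emph{J. Stat. Phys.} 135 (2009).
\bibitem{LSV} C.~Liverani, B.~Saussol and S.~Vaienti. A probabilistic approach to intermittency. \emph{Ergodic Theory Dynam. Systems} 19 (1999).
\bibitem{LW} C.~Liverani and M.~P.~Wojtkowski. Ergodicity in Hamiltonian systems. \emph{Dynamics Reported} 4 (1995).
\bibitem{MV} D.~Marcondes and S.~Vaienti. Metastability of random maps: a resolvent approach. arXiv:2602.12400.
\bibitem{OW} D.~S.~Ornstein and B.~Weiss. Statistical properties of chaotic systems. \emph{Bull. Amer. Math. Soc.} 24 (1991).
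\bibitem{S1} M.~Sasada. Spectral gap for stochastic energy exchange model with nonuniformly positive rate function. \emph{Ann. Probab.} 43 (2015).
\bibitem{S2} M.~Sasada. Thermal conductivity for stochastic energy exchange models. arXiv:1611.08866.
\bibitem{SS} C.~Sch\"utte and M.~Sarich. \emph{Metastability and Markov State Models in Molecular Dynamics}. Amer. Math. Soc., 2013.
\bibitem{Sp} H.~Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.
\bibitem{V} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. Ser. 283, 1993.
\bibitem{W} D.~Wei. Diffusion and mixing in fluid flow via the resolvent estimate. \emph{Sci. China Math.} 64 (2021).
\end{thebibliography}

\end{document}
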